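# Spectrum and stability of large Lotka-Volterra ecosystems with bounded connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an ecosystem with $n$ species, where a typical species has a bounded number of partners and interactions are of order one. The circular and elliptic laws fail in this regime, and the spectrum of the community matrix is usually computed by the non-rigorous cavity method.

We prove that the eigenvalue distribution converges to a limit determined by the local structure of the foodweb. This holds for interactions with bounded densities on every locally convergent sequence of graphs, provided that the interactions are reciprocal in distribution or that the graphs have no sparse cut. In particular, the cavity method is exact for these models.

We then find the exact counterpart of May's criterion at finite connectivity. For tree-like predator-prey webs, and for one-way interactions on tree-like regular expanders, we give a necessary and sufficient condition for a feasible equilibrium to have a positive proportion of unstable modes. It involves fractional moments of the Green function of the limiting tree.

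The proofs use no bound on the least singular value. They rely on an inequality for stable polynomials and on a simultaneous concentration estimate for the minors of the matrix.

## 1 Introduction

### Lotka-Volterra systems and the community matrix

In a Lotka-Volterra (LV) model, the abundances of $n$ species satisfy
$$
\frac{dx_k}{dt}=x_k\Big(r_k-x_k+\sum_{\ell\in[n]}M_{k\ell}x_\ell\Big),\qquad k\in[n].
$$
Any vector $\boldsymbol x$ with positive components is a feasible equilibrium for the growth rates $\boldsymbol r=(I-M)\boldsymbol x$. Its linear stability is governed by the community matrix
$$
\mathcal J_n=\mathrm{diag}(\boldsymbol x)(-I+M_n).
$$
As in [12], we take $\boldsymbol x$ independent of $M_n$. May [19] and Allesina and Tang [4] derived their stability criteria from the circular and elliptic laws, which require each species to have many weak interactions.

### Sparse foodwebs

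Akjouj and Najim [1] studied feasibility and stability for Gaussian interactions carried by a $d$-regular graph, with $d\ge\log n$. The spectrum is now well understood when $d\to\infty$. After earlier work on variance profiles such as [9], Han and Song [15] proved the circular law for doubly stochastic profiles with vanishing entries, and also treated correlated pairs.

Observed foodwebs often have only a few links per species. There is then no averaging, and the spectrum depends on the graph and on the law of the interactions. The cavity method [22, 20] gives predictions for tree-like graphs, which have been applied to stability in [21, 18, 11]. Rigorous limits are available for particular models, notably tridiagonal matrices [13], i.i.d. Bernoulli matrices [23] and unweighted random regular digraphs [17]. To our knowledge, none was known for predator-prey interactions on an Erdős–Rényi graph, or for general deterministic graphs.

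The difficulty is that the eigenvalue distribution of a non-normal matrix is not a local quantity. Removing one entry can move every eigenvalue.

### Models and spectral results

Let $\Delta_n$ be the adjacency matrix of a directed graph on $[n]$ without loops, and write $i\to j$ if $\Delta_{ij}=1$. A *link* is a pair $\{i,j\}$ with $i\to j$ or $j\to i$, and $\deg(i)$ is the number of links at $i$. The matrix $M_n$ is real and vanishes where $\Delta_n$ does. For a link $e$, let $\xi_e\in\mathbb R$ or $\mathbb R^2$ collect the one or two entries it carries. These two entries may be dependent.

We take $\Delta_n$ and $\boldsymbol x$ deterministic; random ones are handled by conditioning. We assume, for some constant $K$:

- **(H1)** The $\xi_e$ are independent, with densities bounded by $K$ and $\mathbb E\|\xi_e\|^2\le K$. Moreover $1/K\le x_i\le K$.
- **(H2)** The degree of a uniformly chosen vertex is uniformly integrable. Seen from this vertex, the weighted graph $(\Delta_n,M_n,\boldsymbol x)$ converges in distribution, for the local topology [3], to a random weighted graph with root $o$.

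We also need one of the following two conditions.

- **(R) Reciprocity in distribution.** $\Delta_n$ is symmetric, and $(M_{ij},M_{ji})$ has the same law as $(M_{ji},M_{ij})$.
- **(E) No sparse cut.** For every $\varepsilon>0$ there is $c>0$ such that, for $n$ large, every set $S$ with $\varepsilon n\le|S|\le(1-\varepsilon)n$ sends at least $cn$ arrows to its complement.

For $z\in\mathbb C$, set
$$
z_i=1+z/x_i,\qquad Y=\mathrm{diag}(z_i)-M,\qquad\text{so that}\qquad z-\mathcal J_n=\mathrm{diag}(\boldsymbol x)\,Y .
$$
The same formula defines an operator $Y$ on the limiting graph. We use the following standard facts on unimodular networks [3, 7]. The hermitization of this operator is almost surely essentially self-adjoint on finitely supported vectors, and the entries of its resolvent are the local limits of those of the finite matrices. In particular, the mean singular value distribution of the finite matrices $Y$ converges to $\nu_z$, the mean spectral measure of $|Y|$ at $o$. Define
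$$
U(z)=\mathbb E\log x_o+\int\log s\,\nu_z(ds).
$$

**Theorem 1.** *Assume (H1), (H2), and either (R) or (E). For every $z\notin\mathbb R$, $U(z)$ is finite and*
$$
\frac1n\log|\det(z-\mathcal J_n)|\xrightarrow[n\to\infty]{\mathcal P}U(z).
$$
*The empirical eigenvalue distribution of $\mathcal J_n$ converges weakly in probability to the probability measure $\mu=\frac1{2\pi}\nabla^2U$.*

#### Remarks

1. The measure $\mu$ is the Brown measure of the limiting community matrix. On trees, $\nu_z$ is determined by the recursion (9) below, which is the cavity equation of [22]. Taking $\boldsymbol x=\mathbf 1$ gives the spectrum of $M_n$.
2. Under (R), no geometric assumption is made. The theorem covers Erdős–Rényi graphs, configuration models, lattices and modular webs, with any mixture of signs.
3. Some condition like (R) or (E) is needed. A directed path and a directed cycle with i.i.d. weights have the same local limit. For the path $M_n$ is nilpotent, while for the cycle its eigenvalues approach the circle of radius $\exp\mathbb E\log|M_{12}|$.

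### Stability results

We consider two models satisfying (H1) and (H2), with i.i.d. abundances in $[1/K,K]$.

**Model (A): predator-prey webs.** The graphs are undirected and converge locally to a unimodular Galton–Watson tree. The offspring number $N$ of its non-root vertices satisfies $\mathbb EN>1$ and $\mathbb EN^2<\infty$. The pairs $(M_{ij},M_{ji})$ are i.i.d., satisfy (R), and
$$
M_{ij}M_{ji}<0,\qquad |M_{ij}|\le\kappa .
$$
Supercritical Erdős–Rényi graphs and random regular graphs of degree at least $3$ are examples. We denote by $\mathcal T$ the Galton–Watson tree in which every vertex, including the root $o$, has offspring law $N$.

**Model (B): one-way interactions.** Every vertex has $d\ge2$ incoming and $d$ outgoing arrows, with $d$ fixed. The graphs satisfy (E) and converge locally to a tree, as typical $d$-regular digraphs do. The non-null entries are i.i.d. copies of a variable $\xi$. Here $\mathcal T$ is the $d$-ary tree of vertices reached from $o$ along arrows.

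For a vertex $v\in\mathcal T$ with parent $u$, put $w_v=-M_{uv}M_{vu}$. This is positive in Model (A) and zero in Model (B). For $\mathrm{Re}\,z>0$, let $(g_v)$ be the unique solution with positive real parts (see Lemma 9) of
$$
g_u=\Big(z_u+\sum_{v\text{ child of }u}w_vg_v\Big)^{-1}.\tag{1}
$$
For $v$ in generation $|v|=k$, with ancestors $o=v_0,\dots,v_k=v$, set
$$
R_v=g_o\prod_{l=1}^kM_{v_{l-1}v_l}\,g_{v_l},\qquad
\varphi(z,\gamma)=\limsup_{k\to\infty}\frac1k\log\mathbb E\sum_{|v|=k}|R_v|^{2\gamma}.
$$
The vector $(R_v)$ is the formal Green function of the tree: $\sum_vR_vY_{vu}=\delta_{ou}$.

**Theorem 2.** *In Models (A) and (B), $\mu\{\mathrm{Re}\,\lambda>0\}=0$ if and only if*
$$
\text{for every } z \text{ with }\mathrm{Re}\,z>0\text{ there is }\gamma\in(0,1]\text{ with }\varphi(z,\gamma)\le0.\tag{S}
$$
*Thus, under (S), for each $\varepsilon>0$ only $o_P(n)$ eigenvalues of $\mathcal J_n$ have real part above $\varepsilon$. If (S) fails, there is $c>0$ such that, with probability tending to one, at least $cn$ eigenvalues have positive real part.*

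**Corollary 3.** *In Model (B), whatever the law of the abundances, (S) holds if and only if $d\,\mathbb E|\xi|^{2\gamma}\le1$ for some $\gamma\in(0,1]$. If $\xi\sim\mathcal N(0,\sigma^2/d)$, this reads $\sigma\le\sigma_c(d)$, where $\sigma_c(d)=1$ for $d\ge3$ and $\sigma_c(2)>1$.*

The Gaussian case is the model of [1] with fixed degree and fixed strength. May's threshold is therefore exact as soon as $d\ge3$. For $d=2$, the second-moment formula for the edge of the spectrum [21] does not give the edge of $\mu$. Fractional moments play a similar role in localization on trees [2].

Theorem 2 counts unstable modes. It does not exclude a few isolated ones under (S), which a single short cycle with strong weights can create.

### Notations

The letters $C,c$ denote positive constants independent of $n$. They may depend on $z$ and on the model. We write $\log_+=\max(\log,0)$ and $a^I=\prod_{i\in I}a_i$. A positive vector is identified with the corresponding diagonal matrix, and a scalar with a constant vector.

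### Organization of the paper

Section 2 gives estimates on minors and the strategy of proof. Theorem 1 is proved in Section 3. Theorem 2 is proved in Section 4 for Model (A) and in Section 5 for Model (B). Section 6 concludes.

## 2 Minors of the interaction matrix and strategy of proof

In Sections 2 and 3, $z\notin\mathbb R$ is fixed, so that $c\le|z_i|\le C$. By (H2), there are at most $Cn$ links.

### 2.1 The minors of $Y$

**Lemma 4.** *Let $q\neq0$ be a complex polynomial, affine in each coordinate of $\xi_e$, and let $\|q\|$ be the largest modulus of its coefficients. There is $s_0>0$, depending only on $K$, such that for $|s|\le s_0$,*
$$
\big|\mathbb E\log|q(\xi_e)|-\log\|q\|\big|\le C,\qquad
\mathbb E\,e^{s(\log|q(\xi_e)|-\mathbb E\log|q(\xi_e)|)}\le e^{Cs^2}.
$$

*Proof.* Take $\|q\|=1$. Then $\mathbb E|q|\le C$ by (H1).

Let $L\ge1$. An affine function $\ell$ of one real variable satisfies $|\ell|\le\varepsilon$ on a subset of $[-L,L]$ of measure at most $4L\varepsilon/\|\ell\|$. In two variables, write $q=\ell_0(t_2)+\ell_1(t_2)t_1$, where one of $\ell_0,\ell_1$ has norm $1$. Apply the bound to that function at level $\sqrt\varepsilon$, and then to $q$ as a function of $t_1$. The set $\{|q|\le\varepsilon\}$ meets $[-L,L]^2$ in measure at most $16L^2\sqrt\varepsilon$.

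With $L=\varepsilon^{-1/8}$, (H1) gives $\mathbb P(|q|\le\varepsilon)\le C\varepsilon^{1/4}$ in both cases. Hence $\mathbb E|q|^{\pm1/8}\le C$, and both claims follow. ∎

For $I,J\subset[n]$ with $|I|=|J|$, let $Y_{[I,J]}$ be the squared modulus of the determinant of $Y$ with rows $I$ and columns $J$ deleted. An empty determinant equals $1$. Put
$$
f(I,J)=\mathbb E\log Y_{[I,J]},\qquad f=f(\emptyset,\emptyset)=\mathbb E\log|\det Y|^2 .
$$
A minor either vanishes identically, and then $f(I,J)=-\infty$, or has an integrable logarithm, by Lemma 4 applied to one link after another.

**Lemma 5.** *There is $c_1\in(0,1)$ such that the following holds with $W_{ij}=c_1\Delta_{ij}$ for $i\ne j$ and $W_{ii}=c_1^{1+\deg(i)}$.*

1. *If $f(I,J)>-\infty$, then $\mathbb E\,e^{s(\log Y_{[I,J]}-f(I,J))}\le e^{Cs^2n}$ for $|s|\le s_0/2$.*
2. *If $i\notin I$ and $j\notin J$, then $f(I,J)\ge f(I\cup\{i\},J\cup\{j\})+\log W_{ij}$.*
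3. *We have $f\le Cn$, and $f(I,I)\ge-Cn$ for all $I$.*

*Proof.* (1) Reveal the links one at a time. Given all links but $e$, the minor is a polynomial as in Lemma 4. By Jensen's inequality, each martingale increment of $\log Y_{[I,J]}$ has conditional Laplace transform at most $e^{Cs^2}$.

(2) Suppose $i\to j$, and view the minor as a polynomial $q$ in $\xi_{\{i,j\}}$. The smaller minor is $\pm\partial q/\partial M_{ij}$, whose coefficients are among those of $q$. The claim follows from Lemma 4.

Suppose $i=j$. By Lemma 4, $\mathbb E\log|q(\xi_e)|\ge\log|q(0)|-C$. Use this to set the links at $i$ to zero, one after another. What remains is $\pm z_i$ times the smaller minor.

(3) The first bound follows from Hadamard's and Jensen's inequalities. The second follows from (2) by deleting all remaining diagonal positions. ∎

Comparisons of this kind appear in Barvinok's analysis of determinant estimators [6].

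### 2.2 Strategy of proof

For vectors $a,b\in\mathbb C^n$, introduce
$$
P(a,b)=\det\begin{pmatrix}a&Y\\-Y^*&b\end{pmatrix}=\sum_{|I|=|J|}a^Ib^J\,Y_{[I,J]},
$$
where the expansion is the Cauchy–Binet formula. For positive $a,b$, put $F(a,b)=\mathbb E\log P(a,b)$. This function is increasing, convex in $(\log a,\log b)$, invariant under $(a,b)\mapsto(ta,b/t)$, and at least $f$. Also $P(\eta,\eta)=\det(\eta^2+Y^*Y)$.

**Proposition 6.** *Under the assumptions of Theorem 1, for every $\delta>0$ there is $\eta>0$ such that $F(\eta,\eta)\le f+\delta n$ for $n$ large.*

*Proof of Theorem 1 from Proposition 6.* By (H2) and the bound $\mathbb E\|Y\|_F^2\le Cn$,
$$
\frac1nF(\eta,\eta)\longrightarrow\int\log(\eta^2+s^2)\,\nu_z(ds).
$$
The right-hand side decreases to $2\int\log s\,d\nu_z$ as $\eta\downarrow0$. Since $f\le F(\eta,\eta)$, Proposition 6 shows that $f/n$ converges to this value, which is finite by Lemma 5(3). Lemma 5(1) then gives the first assertion.

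Finally, $\mathbb E\|\mathcal J_n\|_F^2\le Cn$. Under this bound, convergence in probability of the logarithmic potentials at almost every point implies weak convergence in probability of the eigenvalue distributions; see [8, §4] or [25, §2.8]. ∎

To prove Proposition 6, we first show that it always holds after a deterministic rescaling of rows and columns. This rescaling is an inhomogeneous version of the imaginary gauge of Hatano and Nelson [16]. We then remove it using (R) or (E).

## 3 Proof of Proposition 6

### 3.1 Step 1: A deterministic inequality

A *matching* $\mathfrak m$ is a set of pairs $(i,j)\in[n]^2$ with distinct first coordinates and distinct second coordinates. These coordinates form the sets $I(\mathfrak m)$ and $J(\mathfrak m)$. The next lemma is a variant of the capacity inequalities of Gurvits [14], Anari and Oveis Gharan [5], and Straszak and Vishnoi [24]. We give a full proof.

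**Lemma 7.** *Let $Y$ be any invertible matrix, let $w_{ij}\ge0$ and $\lambda>0$, and set $Z=\sum_{\mathfrak m}Y_{[I(\mathfrak m),J(\mathfrak m)]}\prod_{e\in\mathfrak m}w_e$. Then*
$$
\inf_{a,b>0}\Big\{\log P(a,b)+\lambda^2\sum_{i,j}\frac{w_{ij}}{a_ib_j}\Big\}\le\log Z+2\lambda n .
$$

*Proof.* By continuity of $Z$, we may assume that all $w_{ij}$ are positive. Introduce variables $u_e,v_e$ for $e\in[n]^2$, and let $G(u,v)=P(a,b)$ with $a_i=\sum_ju_{ij}$ and $b_j=\sum_iv_{ij}$.

Call a polynomial *admissible* if it is affine in each variable, has nonnegative coefficients and a positive constant term, and does not vanish when all $\mathrm{Im}\,u_e>0$ and all $\mathrm{Im}\,v_e<0$. The polynomial $G$ is admissible. Indeed, on that domain the matrix $\begin{pmatrix}a&Y\\Y^*&-b\end{pmatrix}$ has positive definite imaginary part.

For admissible $p=p_{00}+p_{10}u_e+p_{01}v_e+p_{11}u_ev_e$, set $T_ep=p_{00}+w_ep_{11}$. Applying all the $T_e$ to $G$ yields $Z$.

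*(a) $T_ep$ is admissible.* Fix the other variables in their half-planes. For $\varepsilon>0$, the polynomial $t\mapsto p(t+\mathrm i\varepsilon,-t-\mathrm i\varepsilon)$ has all its roots in the open lower half-plane. Its constant term $p^\varepsilon_{00}$ is thus nonzero. If $p_{11}\neq0$, the product of its two roots is $-p_{00}^\varepsilon/p_{11}$, which cannot be a positive real number. So $p^\varepsilon_{00}+w_ep_{11}\ne0$. Let $\varepsilon\to0$ and apply Hurwitz's theorem.

*(b) For positive values of the other variables and $0<y<1$,*
$$
T_ep\ \ge\ (w_ey/\mathrm e)^y\inf_{u_e,v_e>0}\frac{p}{(u_ev_e)^y}.\tag{2}
$$
By Hurwitz's theorem, $p$ is still admissible in $(u_e,v_e)$. This forces $p_{10}p_{01}\le p_{00}p_{11}$, since otherwise the zero with $u_e=\mathrm i$ would have $\mathrm{Im}\,v_e<0$.

If $p_{11}=0$, then $p$ does not depend on one of the two variables and the infimum is zero. Otherwise $p\le p_{00}(1+\rho u_e)(1+\rho'v_e)$ for some $\rho,\rho'>0$ with $\rho\rho'=p_{11}/p_{00}$. Put $H=y^{-y}(1-y)^{-(1-y)}$. The infimum is then at most $H^2p_{00}^{1-y}p_{11}^y$. The weighted arithmetic-geometric inequality gives $T_ep\ge Hp_{00}^{1-y}(w_ep_{11})^y$. Since $H\le(\mathrm e/y)^y$, (2) follows.

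*(c) Iteration.* Let $y_{ij}\in(0,1)$, with row sums $m_i$ and column sums $m'_j$. By concavity of the logarithm,
$$
\sum_jy_{ij}\log u_{ij}\le\sum_jy_{ij}\log\frac{a_iy_{ij}}{m_i},
$$
and likewise for $v$. Applying (2) to every $e$ therefore gives
$$
\log Z\ge\sum_e y_e\log\frac{w_e}{\mathrm e\,y_e}+\sum_im_i\log m_i+\sum_jm_j'\log m_j'+\inf_{a,b}\Big\{\log P-\sum_{i,j}y_{ij}\log(a_ib_j)\Big\}.
$$
Using $m\log m\ge m\log(\mathrm e\lambda)-\lambda$, we obtain
$$
\log Z+2\lambda n\ \ge\ \inf_{a,b}\Big\{\log P(a,b)+\sum_{i,j}y_{ij}\log\frac{\mathrm e\,\lambda^2w_{ij}}{y_{ij}a_ib_j}\Big\}.\tag{3}
$$

*(d) Choice of $y$.* The infimum in the lemma is attained. Indeed, on a sublevel set all products $a_ib_j$ are bounded below, and $\prod_ia_ib_i\le P$ is bounded above. The set is thus compact once we normalize $a_1=1$.

At a minimizer $(a^*,b^*)$, put $y_{ij}=\lambda^2w_{ij}/(a_i^*b_j^*)$. Stationarity gives $m_i=\partial\log P/\partial\log a_i<1$ and $m_j'=\partial\log P/\partial\log b_j$. So $y_{ij}<1$, and $(a^*,b^*)$ is a critical point of the function in (3). That function is convex in $(\log a,\log b)$, so its infimum is $\log P(a^*,b^*)+\sum y_{ij}$. This is the infimum in the lemma. ∎

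### 3.2 Step 2: A deterministic rescaling

**Lemma 8.** *For every $\delta>0$ there is $\theta>0$ such that, for $n$ large, some deterministic positive vectors $a,b$ satisfy*
$$
F(a,b)+\theta\sum_{i,j}\frac{W_{ij}}{a_ib_j}\le f+\delta n.\tag{4}
$$

*Proof.* Let
$$
\Xi=\max\big\{|\log Y_{[I,J]}-f(I,J)|-L|I|\big\},
$$
the maximum being over the minors that do not vanish identically. By Lemma 5(1), for $0<s\le s_0/2$,
$$
\mathbb E\,\Xi\le\frac1s\log\Big(2e^{Cs^2n}(1+e^{-sL/2})^{2n}\Big).
$$
Choose $s$ small and then $L$ large, so that $\mathbb E\,\Xi\le\delta n$ for $n$ large.

Fix one realization $Y'$ with $\Xi\le\delta n$, and let $P'$ be its polynomial. Every realization satisfies $Y_{[I,J]}\le e^{\Xi+\delta n+2L|I|}\,Y'_{[I,J]}$. Hence, for all positive $a,b$,
$$
F(a,b)\le2\delta n+\log P'(e^{2L}a,b).\tag{5}
$$

We apply Lemma 7 to $Y'$, with $w=\theta_0W$ and $\lambda=\delta$. Iterating Lemma 5(2) gives $e^{f(I(\mathfrak m),J(\mathfrak m))}\prod_{e\in\mathfrak m}W_e\le e^f$ for every matching. As $W$ has at most $Cn$ nonzero entries,
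$$
Z\le e^{f+\delta n}(1+\theta_0e^L)^{Cn}\le e^{f+2\delta n}
$$
for $\theta_0$ small. So there are $a',b$ with
$$
\log P'(a',b)+\delta^2\theta_0\sum_{i,j}\frac{W_{ij}}{a_i'b_j}\le f+5\delta n .
$$
Take $a=e^{-2L}a'$ and $\theta=\delta^2\theta_0e^{-2L}$. By (5), we get (4) with $7\delta$ in place of $\delta$. ∎

Since $F\ge f$, any solution of (4) satisfies
$$
\theta\sum_{i,j}\frac{W_{ij}}{a_ib_j}\le\delta n.\tag{6}
$$

### 3.3 Step 3: Removing the rescaling under (R)

Under (R), $Y^{\mathsf T}$ has the same law as $Y$, so $F(a,b)=F(b,a)$. Also $W$ is symmetric. The left-hand side of (4) is convex in $(\log a,\log b)$, so we may replace both vectors by $\sqrt{ab}$. Assume then that $a=b$.

The partial derivatives of $F$ in the logarithmic variables lie in $[0,1]$. Therefore
$$
F(\eta,\eta)\le F(a,a)+\sum_i\log_+\frac{\eta^2}{a_i^2}
\le F(a,a)+\sum_i\frac{\theta W_{ii}}{a_i^2}+\sum_i\log_+\frac{\eta^2}{\theta W_{ii}} .
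$$
By uniform integrability of the degrees, the last sum is at most $\delta n$ for $\eta$ small. With (4), this proves Proposition 6 under (R).

### 3.4 Step 4: Removing the rescaling under (E)

Let $a,b$ satisfy (4), normalized so that $1$ is a median of $(a_i)$. For any set $B$, (6) gives
$$
\sum_{i\in B}\log_+\frac1{a_ib_i}\le\delta n+C_\theta\sum_{i\in B}(1+\deg(i)).\tag{7}
$$
With $I=\{i:a_ib_i>1\}$ we have $F(a,b)\ge\sum_{i\in I}\log(a_ib_i)+f(I,I)$. Hence $\sum_i\log_+(a_ib_i)\le Cn$ by Lemma 5(3).

*Most coordinates are of order one.* Fix $\varepsilon\in(0,1/2)$, and let $c$ be given by (E). Take $L$ large. By the bounds above, all but $\varepsilon n$ vertices have $|\log(a_ib_i)|\le L$. Using also (6) and uniform integrability, all but $cn/2$ arrows $i\to j$ satisfy both $a_ib_j\ge e^{-L}$ and $a_jb_j\le e^L$. For these arrows, $a_j\le e^{2L}a_i$.

For $k\in\mathbb Z$, let $S_k=\{i:a_i\le e^{2Lk}\}$. If $\varepsilon n\le|S_k|\le(1-\varepsilon)n$, then by (E) at least $cn/2$ arrows end in $S_{k+1}\setminus S_k$. This can happen for at most $C/c$ values of $k$. So there is $\eta\in(0,1)$, independent of $n$, such that
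$$
B=\{i:\ a_i\notin[\eta,\eta^{-1}]\ \text{ or }\ b_i\notin[\eta,\eta^{-1}]\}
$$
has at most $3\varepsilon n$ elements.

*Truncation.* We have
$$
\partial_{a_i}\log P=\big[(a+Yb^{-1}Y^*)^{-1}\big]_{ii},\qquad
\partial_{b_j}\log P=\big[(b+Y^*a^{-1}Y)^{-1}\big]_{jj}.
$$
The first expression decreases in $a$ and increases in $b$. The second does the opposite.

Let $a'=a\vee\eta$ and $b'=b\wedge\eta^{-1}$. The coordinate moves leading from $(a,b)$ to $(a',b')$ also lead from $(a\wedge\eta,b\vee\eta^{-1})$ to $(\eta,\eta^{-1})$. Along the first path, $a$ is larger and $b$ is smaller than along the second. Thus
$$
\frac{P(a',b')}{P(a,b)}\le\frac{P(\eta,\eta^{-1})}{P(a\wedge\eta,b\vee\eta^{-1})}.
$$
Let $P_B$ be the polynomial of $Y$ with rows and columns $B$ deleted. Keeping only the terms with $B\subset I\cap J$, the right-hand denominator is at least $P_B(1,1)\prod_{i\in B}\min(1,a_ib_i)$. By Fischer's inequality, the numerator satisfies
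$$
P(\eta,\eta^{-1})=P(1,1)\le P_B(1,1)\prod_{i\in B}(1+\|Y_{i\cdot}\|^2)(1+\|Y_{\cdot i}\|^2).
$$
Taking expectations of logarithms and using (7),
$$
F(a',b')\le F(a,b)+\delta n+C_\theta\sum_{i\in B}(1+\deg(i))\le F(a,b)+2\delta n,
$$
provided $\varepsilon$ was chosen small enough in terms of $\delta$ and $\theta$.

Since $a_i'b_i'\ge\min(1,a_ib_i)$, the same argument applies to $(a',b')$ with rows and columns exchanged. It leads to $(a'\wedge\eta^{-1},b'\vee\eta)$ at a further cost $2\delta n$. All coordinates are now at least $\eta$, so $F(\eta,\eta)\le f+5\delta n$. This proves Proposition 6 under (E). ∎

## 4 Proof of Theorem 2 for Model (A)

From now on $\mathrm{Re}\,z>0$, so that $\mathrm{Re}\,z_v\ge1$. Let $N_k$ be the size of generation $k$ of $\mathcal T$.

### 4.1 Step 1: The Green function of the tree

Put $\Pi_v=|R_v/g_v|^2=\prod_{l<|v|}|g_{v_l}|^2M_{v_lv_{l+1}}^2$. Let $\widetilde\Pi_v$ be the same product, computed after replacing $g_v$ by $0$ in (1). It is independent of the subtree rooted at $v$.

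**Lemma 9.** *Run (1) towards the root from arbitrary values with nonnegative real parts in generation $L$. Almost surely, the result converges as $L\to\infty$, uniformly in these values. The limit $(g_v)$ is analytic in $z$ and satisfies $|g_v|\le1$. With $c_0=(1+\kappa^2)^{-2}$,*
$$
c_0\widetilde\Pi_v\le\Pi_v\le\widetilde\Pi_v|g_v|^{-2}.\tag{8}
$$

*Proof.* The recursion preserves the right half-plane and produces values bounded by $r=(1+\mathrm{Re}\,z/K)^{-1}$. Two results at the root differ by at most $2N_{L-1}(\kappa r)^{2(L-1)}$. This tends to zero almost surely when $\mathrm{Re}\,z$ is large. Vitali's theorem, applied to any sequence of such differences, extends the convergence to $\mathrm{Re}\,z>0$.

Let $|v|=k$. Let $T$ be the $k\times k$ tridiagonal matrix indexed by $v_0,\dots,v_{k-1}$, with antisymmetric off-diagonal entries $\pm\sqrt{w_{v_l}}$. Its diagonal entries are $z_{v_l}+\sum w_ug_u$, the sum being over the children of $v_l$ other than $v_{l+1}$. Gaussian elimination gives
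$$
\prod_{l<k}g_{v_l}^{-1}=(1+w_vg_v\tilde g)\det T,
$$
where $\tilde g$ is the last diagonal entry of $T^{-1}$. As $T+T^*\ge2$, we have $|\tilde g|\le1$ and $\mathrm{Re}\,\tilde g\ge0$. Since $\mathrm{Re}(1/g_v)\ge1$, we get $|g_v|\le|1+w_vg_v\tilde g|\le1+\kappa^2$. This is (8). ∎

### 4.2 Step 2: Cavity equations and interpolation

For $t\in[0,1]$, replace $M$ by
$$
M^t_{uv}=\mathrm{sign}(M_{uv})\,|M_{uv}|^{(1+t)/2}|M_{vu}|^{(1-t)/2}.
$$
Then $M^1=M$ and $M^0$ is antisymmetric, while $w$ and $g$ do not depend on $t$. We have $(M^t_{uv})^2=we^{t\tau}$, where $\tau=\log|M_{uv}/M_{vu}|$. This variable is integrable, almost surely nonzero, and symmetric given $w$.

In addition, delete each link independently with probability $\varepsilon$. For the resulting matrix $Y$, let
$$
V_\eta(t,\varepsilon)=\lim_n\frac1n\mathbb E\log\det(\eta^2+Y^*Y),\qquad
V_t(z)=\lim_{\eta\downarrow0}V_\eta(t,0).
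$$
Then $U=\mathbb E\log x_o+V_1/2$. For $t=0$ we have $Y+Y^*\ge2$, so all singular values are at least $1$. Hence $V_0$ is a pointwise limit of nonnegative harmonic functions, and is harmonic on $\{\mathrm{Re}\,z>0\}$.

Let $\mathcal H=\begin{pmatrix}\eta&Y\\-Y^*&\eta\end{pmatrix}$. On the subtree rooted at $u$, the $2\times2$ block of $\mathcal H^{-1}$ at $u$ has the form $\begin{pmatrix}\alpha_u&-\bar h_u\\h_u&\beta_u\end{pmatrix}$, where
$$
\alpha_u=\eta(\eta^2+YY^*)^{-1}_{uu},\qquad\beta_u=\eta(\eta^2+Y^*Y)^{-1}_{uu}.
$$
By (R), $\alpha_u$ and $\beta_u$ have the same law. Schur's formula gives, with sums over the children of $u$ whose links are kept,
$$
\begin{gathered}
p_u=\eta+\sum(M^t_{uv})^2\beta_v,\qquad q_u=\eta+\sum(M^t_{vu})^2\alpha_v,\qquad\zeta_u=z_u+\sum w_vh_v,\\
D_u=p_uq_u+|\zeta_u|^2,\qquad\beta_u=p_u/D_u,\qquad\alpha_u=q_u/D_u,\qquad h_u=\bar\zeta_u/D_u .
\end{gathered}\tag{9}
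$$
This recursion preserves $\mathrm{Re}\,h\ge0$. By approximation with finite trees, $\mathrm{Re}\,h_u\ge0$, $\mathrm{Re}\,\zeta_u\ge1$, $D_u\ge1$ and $|h_u|\le1$.

In the finite graph, adding a link multiplies $\det\mathcal H$ by a continuous function of its weights and of the entries of $\mathcal H^{-1}$ at its two ends. The logarithm of this factor is bounded by $C_\eta$, and its derivative in $t$ by $C_\eta|\tau|$. In the local limit, the two ends carry independent copies of $\mathcal T$, whose root variables we denote without and with primes. A $2\times2$ determinant shows that the factor becomes $e^{\ell(t\tau)}$, where
$$
\ell(s)=\log(Q_0+Q_+e^s+Q_-e^{-s}),
$$
$$
Q_+=w\alpha\beta',\qquad Q_-=w\alpha'\beta,\qquad Q_0=1+2w\,\mathrm{Re}(hh')+\frac{w^2}{DD'} .
$$
Differentiate link by link at finite $n$ and pass to the limit. With $\bar d$ the mean degree, we obtain, in integrated form,
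$$
\partial_tV_\eta=\frac{\bar d}2(1-\varepsilon)\,\mathbb E[\tau\ell'(t\tau)],\qquad
\partial_\varepsilon V_\eta=-\frac{\bar d}2\,\mathbb E[\ell(t\tau)].\tag{10}
$$

We record three estimates.

First, $1/D\ge|h|^2$ gives $Q_0\ge|1+whh'|^2$, and $|1+whh'|\ge|h|\,\mathrm{Re}(1/h)\ge1/|\zeta|$. Hence
$$
c\,(1+N)^{-2}\le Q_0\le C,\tag{11}
$$
where $N$ is the number of children of the first root.

Second, $\tau$ is symmetric given $(Q_0,Q_\pm)$, so
$$
\mathbb E[\tau\ell'(t\tau)]=\frac12\,\mathbb E\Big[|\tau|\int_{-t|\tau|}^{t|\tau|}\ell''(s)\,ds\Big],\qquad
\ell''(s)\ge\frac{Q_0Q_+e^s}{e^{2\ell(s)}}.\tag{12}
$$
In particular, $V_\eta$ is nondecreasing in $t$.

Third, for $t=0$ and $\eta\le1$ we have $\alpha,\beta\le1$, so $\ell(0)\le C$. Therefore
$$
V_\eta(t,\varepsilon)\ge V_\eta(0,\varepsilon)\ge V_0-C\varepsilon.\tag{13}
$$

### 4.3 Step 3: The stable case

**Proposition 10.** *If $\varphi(z,\gamma)\le0$ for some $\gamma\in(0,1]$, then $V_1(z)=V_0(z)$.*

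*Proof.* Take $\varepsilon=0$, and write $R^t,\Pi^t,\widetilde\Pi^t$ for the quantities built from $M^t$. Set
$$
s_k=\mathbb E\sum_{|v|=k}\Pi_v^0\,\mathrm{Re}\,g_v,\qquad r_k=\mathbb E\sum_{|v|=k}|R^0_v|^2 .
$$
The identity $\mathrm{Re}\,g_u=|g_u|^2(\mathrm{Re}\,z_u+\sum w_v\mathrm{Re}\,g_v)$ gives $s_k-s_{k+1}\ge r_k$. By (8) and independence,
$$
s_k\le\mathbb E|g_o|^{-1}\;\mathbb E\sum_{|v|=k}\widetilde\Pi^0_v,\qquad
r_k\ge c_0\,\mathbb E|g_o|^2\;\mathbb E\sum_{|v|=k}\widetilde\Pi^0_v .
$$
So $s_k\le Cr_k$, and both sequences decay exponentially.

Let $t<1$ and $1/\gamma'=t/\gamma+1-t$. Since $|R^t_v|=|R_v^1|^t|R_v^0|^{1-t}$, Hölder's inequality shows that $\mathbb E\sum_{|v|=k}|R^t_v|^{2\gamma'}$ decays exponentially. As $\gamma'\le1$, we get $R^t\in\ell^2$ almost surely.

By essential self-adjointness, $Y^*\overline{R^t}=\delta_o$ holds in the operator sense. Hence $\beta_o\le\eta\|R^t\|^2\to0$ as $\eta\to0$. Thus $Q_\pm\to0$ in probability. By (11) and $|\ell'|\le1$, the derivative $\partial_tV_\eta(t,0)$ is bounded and tends to zero for every $t<1$. Integrate in $t$. ∎

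### 4.4 Step 4: The unstable case

**Proposition 11.** *If $\varphi(z,\gamma)>0$ for all $\gamma\in(0,1]$, then $V_1>V_0$ on a neighborhood of $z$.*

*Proof. (a) A finite-volume condition.* Let $\Lambda_k$ be the mean counting measure of the points $\log(c_0\widetilde\Pi_v)$, $|v|=k$. We apply (8) in the tree deprived of a subtree of generation $k+l$ and use independence. This shows that $\Lambda_{k+l}$ dominates $\Lambda_k*\Lambda_l$ on nonnegative increasing functions.

By (8), $|R_v|^2\le\widetilde\Pi_v$. So for each $\gamma\in[0,1]$ some $k$ satisfies $\int e^{\gamma y}d\Lambda_k>1$; for $\gamma=0$ this is $\mathbb EN>1$. The inequality persists for nearby $\gamma$ and for multiples of $k$. By compactness, a single $k$ works for all $\gamma\in[0,1]$.

Let $m_*>1$ be the minimum of $\int e^{\gamma y}d\Lambda_k$ over $[0,1]$, attained at $\gamma_*$. Let $(\Sigma_j)$ be the random walk with step law $m_*^{-1}e^{\gamma_*y}\Lambda_k(dy)$. Then
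$$
\int\min(1,e^y)\,d\Lambda_k^{*j}=m_*^j\;\mathbb E\min\big(e^{-\gamma_*\Sigma_j},e^{(1-\gamma_*)\Sigma_j}\big).
$$
The drift of the walk is zero if $0<\gamma_*<1$, nonnegative if $\gamma_*=0$, and nonpositive if $\gamma_*=1$. In each case the last expectation is $e^{-o(j)}$, by the law of large numbers. Hence, for a suitable larger $k$,
$$
m(t):=\mathbb E\sum_{|v|=k}\min(1,c_0\widetilde\Pi^t_v)>1\tag{14}
$$
at $t=1$. By continuity, (14) holds for $t\in[t_0,1]$, with some $t_0\in(0,1)$, and on a neighborhood of $z$. Fix a point of this neighborhood and suppose that $V_1=V_0$ there.

*(b) The variables $\alpha,\beta$ vanish along a sequence.* Let $\delta\in(0,1/2)$. Choose successively:

- $\eta_0\le\delta$ such that $V_{\eta_0}(1,0)\le V_0+\delta$;
- $\varepsilon_0\le\delta$ such that $V_{\eta_0}(1,\varepsilon)\le V_0+2\delta$ for all $\varepsilon\le\varepsilon_0$;
- $\eta\le\eta_0$ such that $V_\eta(1,0)\le V_0+\varepsilon_0$.

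By (13) and monotonicity in $\eta$ and $t$, for all $\varepsilon\le\varepsilon_0$ and all $t$,
$$
V_\eta(1,\varepsilon)-V_\eta(0,\varepsilon)\le C\delta,\qquad V_\eta(t,0)-V_\eta(t,\varepsilon_0)\le C\varepsilon_0 .
$$
By (10), (11) and Markov's inequality, there is $(t,\varepsilon)\in[t_0,1]\times[0,\varepsilon_0]$ at which
$$
\mathbb E[\tau\ell'(t\tau)]\le C\delta,\qquad\mathbb E\log(1+Q_+e^{t\tau}+Q_-e^{-t\tau})\le C .
$$
Let $\delta\to0$ along a sequence for which $t\to t_*$. The second bound shows that $Q_\pm$ are tight. The first, with (11) and (12), then forces $Q_+\to0$ in probability. Since $\alpha$ and $\beta'$ are i.i.d., both tend to zero in probability.

It follows that $p_uq_u\to0$ in probability at every vertex. By (9), $|h_u-1/\zeta_u|\le p_uq_u$. With probability tending to one, no link is deleted in any fixed number of generations. Lemma 9 thus gives $h_u\to g_u$ and $1/D_u\to|g_u|^2$ in probability.

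*(c) Contradiction.* We use Laplace transforms, as for smoothing equations [10]. Iterating (9) gives
$$
\beta_o\ge\sum_{|v|=k}\widehat\Pi_v\beta_v,\qquad\widehat\Pi_v=\prod_{l<k}\frac{(M^t_{v_lv_{l+1}})^2}{D_{v_l}},
$$
where deleted links have weight zero. By (b), $\widehat\Pi_v\to\Pi_v^{t_*}\ge c_0\widetilde\Pi_v^{t_*}$ in probability. Given the first $k$ generations, the $\beta_v$ are i.i.d. copies of $\beta_o$.

Let $\psi(y)=1-e^{-y}$, $m=m(t_*)$ and $\rho=(m-1)/(2\mathbb EN_k^2)\in(0,1)$. Since $\beta_o>0$, along the sequence we can choose $\lambda$ with $\mathbb E\psi(\lambda\beta_o)=\rho$. Concavity of $\psi$ and inclusion-exclusion give
$$
\psi(\lambda\beta_o)\ge\sum_{|v|=k}\min(1,\widehat\Pi_v)\,\psi(\lambda\beta_v)-\sum_{v\ne v'}\psi(\lambda\beta_v)\psi(\lambda\beta_{v'}).
$$
Take expectations and recall that $\widetilde\Pi_v$ is independent of $\beta_v$. We find
$$
\rho\ge m\rho-\rho^2\,\mathbb EN_k^2-o(1)=\rho+\frac{(m-1)\rho}2-o(1),
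$$
which is impossible. ∎

### 4.5 End of the proof

If (S) holds, Proposition 10 shows that $U$ is harmonic on the right half-plane. So $\mu$ gives this half-plane no mass.

Conversely, suppose that $\mu$ gives it no mass. Then $V_1$ agrees there, almost everywhere, with a harmonic function. For $\mathrm{Re}\,z$ large, the bound $|g_v|\le(1+\mathrm{Re}\,z/K)^{-1}$ gives $\varphi(z,1)<0$, so this function equals $V_0$ there. By unique continuation it equals $V_0$ on the whole half-plane. Proposition 11 then implies (S).

The statements on eigenvalue counts follow from Theorem 1 and the portmanteau theorem. ∎

## 5 Proofs of Theorem 2 for Model (B) and of Corollary 3

Here $w=0$, $g_v=1/z_v$ and $\widetilde\Pi_v=\Pi_v$, so that
$$
\varphi(z,\gamma)=\log\big(d\;\mathbb E|\xi|^{2\gamma}\;\mathbb E|z_o|^{-2\gamma}\big).
$$
We interpolate with $M^t=tM$ and delete no link. Then $V_0=\mathbb E\log|z_o|^2$ is harmonic.

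Cutting an arrow of the limiting tree leaves two independent trees. Let $\alpha$ be the variable of (9) at the tail of the arrow, and $\beta'$ the variable at its head. Reversing all arrows shows that they have the same law. In (9), $p_u$ involves only head variables and $q_u$ only tail variables. The factor attached to the arrow is $1+t^2\xi^2\alpha\beta'$, so (10) becomes
$$
\partial_tV_\eta=2d\;\mathbb E\,\frac{t\xi^2\alpha\beta'}{1+t^2\xi^2\alpha\beta'}\ \in\ [0,2d/t].
$$

Suppose that $\varphi(z,\gamma)\le0$ for some $\gamma\in(0,1]$. For $t<1$, the moments $\mathbb E\sum_{|v|=k}|R^t_v|^{2\gamma}$ decay exponentially. As in Proposition 10, $\beta'\to0$, and therefore $V_1=V_t$ for all $t>0$. Since $V_0\le V_t\le V_\eta(t)$ and $V_\eta$ is continuous at $t=0$, we get $V_1=V_0$.

Suppose instead that $\varphi(z,\gamma)>0$ for all $\gamma\in(0,1]$. Part (a) of the proof of Proposition 11 applies with $c_0=1$ and gives (14) near $z$. If $V_1=V_0$ at such a point, then $\int_{t_0}^1\partial_tV_\eta\,dt\to0$. So $\alpha\beta'\to0$ in probability along a sequence with $\eta\to0$ and $t\to t_*\in[t_0,1]$. Hence $\alpha,\beta'\to0$ and $D_u\to|z_u|^2$. Part (c) gives the same contradiction. Section 4.5 now applies, which proves Theorem 2. ∎

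*Proof of Corollary 3.* We have $|z_o|\ge1$, and $z_o\to1$ uniformly as $z\to0$. The function $\gamma\mapsto d\,\mathbb E|\xi|^{2\gamma}$ is continuous on $[0,1]$ and exceeds $1$ at $\gamma=0$. This gives the first claim.

In the Gaussian case, let $A\sim\mathcal N(0,1)$ and $k(\gamma)=\log(d\,\mathbb E|A|^{2\gamma})$. The condition reads $\sigma\le\sigma_c(d)$, where
$$
\sigma_c(d)^2=d\,\max_{0<\gamma\le1}e^{-k(\gamma)/\gamma}.
$$
The value at $\gamma=1$ is $1$. As $k$ is convex, the maximum is attained at $\gamma=1$ exactly when $k'(1)\le k(1)$, that is, when $\mathbb E[A^2\log A^2]\le\log d$. Finally, $\mathbb E[A^2\log A^2]=0.729\ldots$ lies strictly between $\log2$ and $\log3$. ∎

## 6 Conclusion

For continuously distributed interactions, the only obstruction to a local description of the spectrum is a diagonal rescaling that drifts across the foodweb (Lemma 8). Reciprocity in distribution removes this obstruction, and so does the absence of sparse cuts. On tree-like webs, this yields the exact onset of macroscopic instability at finite connectivity.

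Our method uses the densities in Lemma 4, and it does not see isolated eigenvalues.

**Open question.** Does Theorem 1 hold under (R) for discrete interactions? In Model (A) on graphs of large girth, what is the threshold for the absence of any unstable eigenvalue?
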